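\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title{Large-Order Growth of the Scaling Exponents\\ in the Rough Kraichnan Model}
\author{Claude}
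\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the structure function exponents $\zeta_p$ of the stationary Kraichnan passive scalar grow as $p\to\infty$, in every dimension $d\ge2$ and for velocity exponents $0<\xi\le1$. For $\xi<1$ they are of exact order $(\log p)^{1-\xi}$. At the critical value $\xi=1$ they equal $(\log\log p)^{3/2+o(1)}$. None of the proposed laws (square-root growth, logarithmic growth, saturation) is therefore correct in this range. Our estimates are uniform in $p$ and also give the probability of a scalar front.

\medskip\noindent Key words: Kraichnan model, passive scalar, intermittency, structure functions, stochastic flows of kernels, coupling

\medskip\noindent MSC (2020) subject classification: 76F25, 60H15, 60K37
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{Kraichnan model} \cite{Kr68} is the standard testing ground for theories of turbulent intermittency. It describes a scalar $\theta$ which is injected at large scales and carried by an incompressible Gaussian velocity field. The velocity is white in time and has spatial H\"older exponent $\xi/2$. The main objects of interest are the exponents in
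\[
\E|\theta(x)-\theta(y)|^p\approx|x-y|^{\zeta_p},\qquad |x-y|\to0 .
\]
The moments of $\theta$ satisfy closed equations, and the one of second order gives $\zeta_2=2-\xi$. Formal expansions for small $\xi$ \cite{GK} and large dimension \cite{CFKL} indicate that the higher exponents fall below $p\zeta_2/2$. A survey is given in \cite{FGV}.

These expansions do not reach large $p$, and the predictions for this regime disagree. The closure of \cite{Kr94} leads to growth like $\sqrt p$. Instanton calculations give a finite limit, called \emph{saturation}, for $\xi>1$ \cite{Ch} and in large dimension \cite{BL}. Saturation has been observed numerically for nearly smooth velocities and is commonly expected for all $\xi$, see \cite{CLMV}. A mean-field computation for $d=2$, $\xi=2/3$ produces growth like $\log p$ instead \cite{Do}, and the discrepancy is left there as an open problem.

The rigorous theory starts from the flow of kernels constructed in \cite{LR02,LR04}. Anomalous dissipation and the sharp gain of regularity are derived from the two-point equation in \cite{Ro,GGM,DGP}. For $p>2$, the optimal $W^{s,p}$ estimate for the unforced problem with worst-case rough data is identified in \cite{DGP,BP}. As the authors of \cite{BP} point out, this says nothing about the stationary regime. The first-order anomaly for time-independent flows is established in \cite{frozen}. We know of no rigorous result in the literature on the rate of growth of the stationary exponents.

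We prove here that
\[
\zeta_p\asymp(\log p)^{1-\xi}\quad(0<\xi<1),\qquad\qquad \zeta_p=(\log\log p)^{3/2+o(1)}\quad(\xi=1).
\]
The mechanism is as follows. A large increment requires the particle clouds issued from two nearby points to stay apart, and the $p$-th moment tolerates a leak of about $1/p$ per scale. Pulling the clouds apart at speed $v$ has probability about $\ee^{-v}$ per scale. The leak averaged over the velocity field is then also about $\ee^{-v}$, which suggests $v\approx\log p$. In a typical realisation of the field, however, the leak is only $\exp(-v^{1/(1-\xi)})$ for $\xi<1$ and $\exp(-\exp(v^{2/3+o(1)}))$ for $\xi=1$.

The main work lies in proving this last statement in both directions. We enlarge the system by auxiliary particles, so that every probabilistic estimate reduces to the closed two-point motion. Three known ideas enter. The picture of two separating drops is that of \cite{Ch}. The weighted coupling distance is taken from the proof of Harris' theorem in \cite{HM}. Counting dyadic approximations of a path and charging their bends to a convex functional goes back to \cite{LS}; see \cite{OPW} for curves in a Brownian potential.

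Section \ref{s:setup} describes the model. The theorems and the two estimates behind them are stated in Section \ref{s:main} and compared with the predictions in Section \ref{s:ex}. Section \ref{s:proofs} contains the proofs, and the Appendix collects auxiliary bounds for the two-point motion.

\subsection*{Notation used throughout}

We fix $d\ge2$ and $\xi\in(0,1]$ and put $\gamma:=2-\xi$. Constants $c,C\in(0,\infty)$ may change from line to line. They depend on $d$, $\xi$, the forcing and the data fixed in the statement at hand, but never on the cutoff $m$ introduced below. We write $a\asymp b$ for $cb\le a\le Cb$. Closed balls are denoted by $B(x,r)$ and the first unit vector by $e_1$. For a signed measure, $\|\mu\|:=|\mu|(\R^d)$. For a random vector, $\|X\|_\psi:=\inf\{s:\E\ee^{|X|/s}\le2\}$. The supremum of $|M|$ over the time interval under consideration is $M^*$. Finally, $\PP^W$ and $\E^W$ denote conditioning on the velocity field $W$.

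\section{The setup}\label{s:setup}

\subsection{The velocity field and its flow of kernels}

For $m\in(0,1]$ let $W$ be the centred Gaussian vector field on $\R_+\times\R^d$ with $\E[W(s,x)\otimes W(t,y)]=(s\wedge t)\Gamma_m(x-y)$, where
\[
\Gamma_m(x):=\int_{\R^d}\frac{\cos(k\cdot x)}{(m^2+|k|^2)^{(d+\xi)/2}}\Big(\mathrm I-\frac{k\otimes k}{|k|^2}\Big)\dd k .
\]
The matrix $Q(x):=\Gamma_m(0)-\Gamma_m(x)$ satisfies
\begin{equation}\label{e:Q}
c\,(|x|\wedge m^{-1})^\xi\,\mathrm I\le Q(x)\le C|x|^\xi\,\mathrm I .
\end{equation}
For the upper bound replace $m$ by $0$, and for the lower bound integrate only over $|k|\ge m\vee|x|^{-1}$. We put $q(r):=e_1\cdot Q(re_1)e_1$. The following facts are due to Le Jan and Raimond \cite{LR02,LR04}; see in particular \cite[Sections 3, 6, 10]{LR02}.

\begin{proposition}\label{p:LR}
The equation $\mathrm dX_t=W(\mathrm dt,X_t)$ is solved by a unique flow of Markov kernels $K_{s,t}(x,\mathrm dy)$ such that $K_{s,t}$ depends only on the increments of $W$ on $[s,t]$. Call a continuous process a \textbf{particle} if, given $W$, it is Markov with these kernels.
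\begin{enumerate}
\item Particles which are conditionally independent given $W$ solve the equation in a common filtration in which $W$ is Brownian.
\item The distance of two such particles is the Feller diffusion on $[0,\infty)$ with generator $\mathcal Af=r^{1-d}(r^{d-1}qf')'$, for which $0$ is an entrance boundary.
\end{enumerate}
\end{proposition}

We write $K_t:=K_{0,t}$ and denote the semigroup of $\mathcal A$ by $P_t$. Distinct particles are always conditionally independent given $W$. The law of the flow is invariant under time shifts and isometries of $\R^d$. Measuring length in units of $\rho$ and time in units of $\rho^\gamma$ turns the model with cutoff $m$ into the one with cutoff $m\rho$. Estimates which are uniform in $m\le1$ can therefore be applied at every scale $\rho\le1$.

\subsection{The stationary scalar}\label{s:scalar}

Let $F$ be a centred Gaussian field, independent of $W$, with $\E[F(s,x)F(t,y)]=(s\wedge t)\chi(x-y)$. Whenever the scalar is considered, we impose

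\begin{assumption}\label{a:A}
We have $m=1$, and $\chi\ne0$ is a radial, positive definite Schwartz function. If $d=2$, then $\int\chi=0$.
\end{assumption}

Consider $\mathrm d\theta+\circ\,\mathrm dW\cdot\nabla\theta=\mathrm dF$ at zero diffusivity. After reversing time, its stationary solution at a fixed instant is
\[
\theta(x)=\int_0^\infty\!\!\int K_t(x,\mathrm dy)\,F(\mathrm dt,y).
\]
For a finite signed measure $\mu$ put
\[
\|\mu\|_\chi^2:=\iint\chi(x-y)\mu(\mathrm dx)\mu(\mathrm dy),\qquad V(\mu):=\int_0^\infty\|\mu K_t\|_\chi^2\dd t .
\]
Given $W$, the increment $\theta(x)-\theta(y)$ is centred Gaussian with variance $V(\delta_x-\delta_y)$.

\begin{lemma}\label{l:V}
If $\mu(\R^d)=0$, then $\E V(\mu)^{p/2}\le(Cp)^{p/2}\|\mu\|^p$ for all $p\ge2$.
\end{lemma}

\begin{definition}
The \textbf{structure function} of order $p$ is $S_p(r):=\E|\theta(re_1)-\theta(0)|^p$. The lower and upper limits of $\log S_p(r)/\log r$ as $r\downarrow0$ are the \textbf{scaling exponents} $\underline\zeta_p$ and $\overline\zeta_p$.
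\end{definition}

\section{Main results}\label{s:main}

\subsection{Structure functions and fronts}\label{s:thm}

For large $p$ define $\Psi_-(p):=\Psi_+(p):=(\log p)^{1-\xi}$ if $\xi<1$, and
\[
\Psi_-(p):=\Big(\frac{\log\log p}{\log\log\log p}\Big)^{3/2},\qquad
\Psi_+(p):=(\log\log p)^{3/2}(\log\log\log p)^2\qquad\text{if }\xi=1 .
\]

\begin{theorem}\label{t:main}
Under Assumption \ref{a:A} there are $p_0<\infty$ and $r_0>0$ such that
\[
c^p\,r^{C\Psi_+(p)}\le S_p(r)\le(Cp)^p\,r^{c\Psi_-(p)}\qquad\text{for all real }p\ge p_0\text{ and }0<r\le r_0 .
\]
\end{theorem}

Letting $r\downarrow0$ gives the laws announced in the introduction.

\begin{corollary}\label{c:zeta}
For $p\ge p_0$ we have $c\Psi_-(p)\le\underline\zeta_p\le\overline\zeta_p\le C\Psi_+(p)$.
\end{corollary}

Saturation is usually explained by fronts, that is, by increments of order one whose probability is a fixed power of $r$ \cite{CLMV}. For $\xi\le1$ fronts are slightly rarer than that.

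\begin{theorem}\label{t:front}
Under Assumption \ref{a:A}, for every $h>0$ and all sufficiently small $r$,
\[
r^{C\Psi_+(\log(1/r))}\le\PP\big(|\theta(re_1)-\theta(0)|>h\big)\le r^{c\Psi_-(\log(1/r))}.
\]
\end{theorem}

\begin{remark}
We neither assume nor prove that $\underline\zeta_p=\overline\zeta_p$, and we do not identify the leading constant. For $\xi=1$ the two bounds differ by a power of $\log\log\log p$. The range $1<\xi<2$ is not treated.
\end{remark}

\subsection{Quenched estimates for the flow}\label{s:quenched}

The theorems rest on two propositions, both uniform in $m\in(0,1]$. The first says that it is costly to keep two clouds apart. Define their \emph{overlap} by $O_t(x,y):=1-\frac12\|K_t(x,\cdot)-K_t(y,\cdot)\|$.

\begin{proposition}\label{p:overlap}
For every large $p$ there is $R$ with $R^\gamma\asymp\Psi_-(p)$ such that
\[
\PP\big(O_1(x,y)<p^{-1/2}\big)\le2\exp(-cR^\gamma)\qquad\text{whenever }|x-y|\le R .
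\]
\end{proposition}

The second says that, at a comparable cost, the flow imitates a given smooth map up to a leak of $1/p$.

\begin{proposition}\label{p:steer}
Let $\Phi$ be the time-one map of a smooth, compactly supported, divergence-free vector field $g$, and let $R,\delta>0$. For every large $p$ there is $\tau>0$ with the following property. For any finite positive measure $\nu$ with a first moment, with probability at least $\exp(-C\Psi_+(p))$ there is a point $Y$ such that
\begin{align}
\int_{B(0,R)}K_\tau\big(x,B(Y+\Phi(x),\delta)^c\big)\,\nu(\mathrm dx)&\le\|\nu\|/p,\label{e:s1}\\
\iint|y-Y-\Phi(x)|\,K_\tau(x,\mathrm dy)\,\nu(\mathrm dx)&\le\delta\int(1+|x|)\,\nu(\mathrm dx).\label{e:s2}
\end{align}
The point $Y$ depends only on $W|_{[0,\tau]}$ and on independent auxiliary randomness.
\end{proposition}

\section{Examples}\label{s:ex}

\begin{example}
Let $d=2$ and $\xi=2/3$, with $\widehat\chi$ supported in an annulus. These are the values of $d$ and $\xi$ in \cite{Do}. The exponents are of order $(\log p)^{1/3}$, so both the logarithmic law obtained there and saturation fail.
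\end{example}

\begin{example}
Let $d\ge3$, $\xi=1$ and $\chi(x)=\ee^{-|x|^2}$. The exponents diverge in every fixed dimension, but only like $(\log\log p)^{3/2+o(1)}$. Since $p_0$ and the constants depend on $d$, this is compatible with the plateau found in \cite{BL} when $d\to\infty$ with $p/d$ fixed.
\end{example}

\section{Proofs}\label{s:proofs}

\subsection{Proofs for Section \ref{s:setup}}

\begin{proof}[Proof of Lemma \ref{l:V}]
Regard $\chi$ as a function of the radius and let
\[
G(r):=\int_0^r\frac{s^{1-d}}{q(s)}\int_0^s\chi(u)u^{d-1}\dd u\dd s .
\]
Then $\mathcal AG=\chi$, and $G$ is bounded and continuous by \eqref{e:Q} and Assumption \ref{a:A}. Hence $\int_0^TP_t\chi\dd t=P_TG-G$ is bounded uniformly in $T$. This shows that $\theta(x)$ is well defined in $L^2$ and that
\[
\E V(\delta_x-\delta_y)=2\int_0^\infty\big(P_t\chi(0)-P_t\chi(|x-y|)\big)\dd t\le C .
\]
As $V^{1/2}$ is a seminorm, $\E V(\mu)\le C\|\mu\|^2$ whenever $\mu(\R^d)=0$. By the flow property, the same bound holds for the conditional expectation of $\int_t^\infty\|\mu K_s\|_\chi^2\dd s$ given the past at time $t$. Write $V^n$ as $n!$ times an integral over ordered times and condition successively. This gives $\E V(\mu)^n\le n!\,C^n\|\mu\|^{2n}$, and Jensen's inequality covers all $p\ge2$.
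\end{proof}

\subsection{Proofs for Section \ref{s:thm}}

In this subsection we take Propositions \ref{p:overlap} and \ref{p:steer} for granted.

\subsubsection{Contraction in total variation}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:main}]
Take $R$ from Proposition \ref{p:overlap}. Put $v:=R^\gamma$ and $\beta:=\varepsilon v/p\le1$, with a small constant $\varepsilon$.

Given $W$, let $(X',Y')$ be a maximal coupling of $K_1(x,\cdot)$ and $K_1(y,\cdot)$, where $x\ne y$. Put $s:=|x-y|/R$ and
\[
J:=\frac{\PP^W(X'\ne Y')+\beta\,\E^W|X'-Y'|/(4R)}{1+\beta s}.
\]
We claim that, uniformly in $x,y$ and $m$,
\begin{equation}\label{e:J}
\E J^p\le\ee^{-cv}.
\end{equation}
Let $Y''$ be the position at time $1$ of a further particle from $y$, and let
\[
D:=R^{-1}\E^W\big(|X'-Y''-(x-y)|+|Y'-Y''|\big).
\]
Both $(X',Y'')$ and $(Y',Y'')$ have the law of a pair of particles. For $h\ge R(s\vee1)/2$ the tail bound of Lemma \ref{l:pair} is at most $C\exp(-chv/R)$. The inequalities of Jensen and Cauchy--Schwarz thus give
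\begin{equation}\label{e:D}
\E\ee^{aD}\le C\ee^{a(s\vee1)},\qquad 0\le a\le cv .
\end{equation}
Since $\E^W|X'-Y'|\le R(s+D)$ and $J^p\le\ee^{p(J-1)}$,
\[
J^p\le\exp\Big(\frac{-pO_1(x,y)+\varepsilon v(D-3s)/4}{1+\beta s}\Big).
\]
If $s\ge1$, then $s/(1+\beta s)\ge\frac12$ and \eqref{e:D} yields $\E J^p\le C\ee^{-\varepsilon v/4}$. If $s<1$, then by Proposition \ref{p:overlap}
\[
\E J^p\le\big(\E\ee^{-pO_1}\big)^{1/2}\big(\E\ee^{\varepsilon vD/2}\big)^{1/2}\le C\big(\ee^{-\sqrt p}+2\ee^{-cv}\big)^{1/2}\ee^{\varepsilon v/4}.
\]
This proves \eqref{e:J} for small $\varepsilon$ and large $p$.

Now let $\rho_k:=4^kr$, $t_k:=\sum_{i<k}\rho_i^\gamma$, and let $n$ be the first index with $\rho_n\ge\sqrt r$. Start from $(X_0,Y_0)=(re_1,0)$ and apply the maximal coupling on each interval $[t_k,t_{k+1}]$. Put
\[
A_k:=\PP^W(X_k\ne Y_k)+\beta\,\E^W|X_k-Y_k|/(R\rho_k).
\]
Then $A_{k+1}$ is $A_k$ times an average of variables $J$ at scale $\rho_k$. The weights of this average depend only on $W|_{[0,t_k]}$. By Jensen's inequality and \eqref{e:J}, $\E A_{k+1}^p\le\ee^{-cv}\E A_k^p$ for $k<n$.

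For $\mu:=\delta_{re_1}-\delta_0$ we have $\|\mu K_{t_n}\|\le2A_n$ and $A_0\le2$, so $\E\|\mu K_{t_n}\|^p\le4^pr^{cv}$. Split the integral $V(\mu)$ at $t_n\le C\sqrt r$ and apply Lemma \ref{l:V} to the second part. We obtain
\[
\E V(\mu)^{p/2}\le C^pr^{p/4}+(Cp)^{p/2}r^{cv}.
\]
The claim follows because $S_p(r)\le p^{p/2}\E V(\mu)^{p/2}$ and $v\asymp\Psi_-(p)$.
\end{proof}

\subsubsection{Keeping two clouds apart}

Leaked mass of one sign may cancel surviving mass of the other sign. We therefore follow the whole signed measure. Call $\mu$ \emph{$(\eta,I)$-split with amplitude $a$ at scale $\rho$} if its image under some map $x\mapsto(x-y)/\rho$ is $a(\nu^+-\nu^-)$, with probability measures $\nu^\pm$ such that
\[
\nu^\pm\big(B(\pm e_1,\tfrac12)\big)\ge1-\eta,\qquad\int|x|\dd(\nu^++\nu^-)\le I .
\]
The splitting is \emph{sharp} if in addition $\nu^\pm(B(\pm e_1,\eta_0))\ge1-\eta_0$. Since $\chi(x)<\chi(0)$ for $x\ne0$, we can fix $\eta_0\le\frac18$ so small that
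\begin{equation}\label{e:sharp}
\|\mu\|_\chi^2\ge ca^2\qquad\text{for every sharp splitting at a scale }\rho\in[\tfrac12,1].
\end{equation}

We use one family of maps. Let $H_\pm\subset\{\pm x_1>0\}$ be compact and $\Lambda>0$. Choose $\phi\in C_c^\infty$ equal to $\pm\Lambda$ near $H_\pm\pm[0,\Lambda]e_1$. The field
\begin{equation}\label{e:g}
g:=\big(\partial_2(x_2\phi),-\partial_1(x_2\phi),0,\dots,0\big)
\end{equation}
is divergence-free, and its time-one map translates $H_\pm$ by $\pm\Lambda e_1$.

\begin{lemma}\label{l:double}
There is $I_0\ge2$ with the following property. Let $p$ be large and let $\mu$ be $(\eta,I)$-split with amplitude $a$ at scale $\rho\le1$. With probability at least $\exp(-C\Psi_+(p))$ the flow turns $\mu$, in a deterministic time, into a measure which is $(\eta+\frac2p,\frac34I+\frac18I_0)$-split with amplitude $a$ at scale $2\rho$.
\end{lemma}

\begin{proof}
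Rescale to $\rho=1$. Apply Proposition \ref{p:steer} to $\nu^++\nu^-$ and \eqref{e:g}, with $H_\pm=B(\pm e_1,\frac12)$, $\Lambda=1$, $R=2$ and $\delta=\frac12$. By \eqref{e:s1}, the images of $\nu^\pm$ give mass at least $1-\eta-2/p$ to $B(Y\pm2e_1,1)$. By \eqref{e:s2} and $|\Phi(x)|\le|x|+C$, their first moments about $Y$ add up to at most $\frac32I+C$. Now divide all lengths by $2$.
\end{proof}

The next lemma removes the accumulated leak at a bounded cost.

\begin{lemma}\label{l:regen}
There are constants $I_1$ and $\Lambda=2^\lambda$, $\lambda\in\mathbb N$, with the following property. Let $\mu$ be $(\frac14,I_0)$-split with amplitude $a$ at scale $\rho\le1/\Lambda$. With probability at least $c$ the flow turns $\mu$, in a deterministic time, into a measure which is sharply $(\frac18,I_1)$-split with amplitude at least $a/4$ at scale $\Lambda\rho$.
\end{lemma}

\begin{proof}
Assume $a=\rho=1$, so that $m\le1/\Lambda$, and put $\nu:=\nu^++\nu^-$. We choose a small $\delta$, then a large $T$, then a large $\Lambda\ge T^{1/\gamma}$. In terms of the form $C\delta$ the constant is independent of all three.

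For $|s|\le\frac14$ we have $\mu(x_1>s)\ge\frac12$. For some such $s$ the strip $\{|x_1-s|<\delta\}$ has $\nu$-mass at most $C\delta$. Translate so that $s=0$ and put $H_\pm:=\{|x|\le1/\delta,\ \pm x_1\ge\delta\}$. By the first moment bound, the $\nu$-mass outside $H_+\cup H_-$ is at most $C\delta$. In particular $a_\pm:=\pm\mu(H_\pm)\ge\frac12-C\delta$.

Apply Proposition \ref{p:steer} to \eqref{e:g}, with $R=1/\delta$ and a fixed large $p\ge1/\delta$, and recentre at $Y$. With probability at least $c$, the image of $\mu$ is within $C\delta$ in total variation of a sum $\mu_++\mu_-$, where $\mu_\pm$ is carried by $B(\pm\Lambda e_1,2/\delta)$, has total mass $\pm a_\pm$ and satisfies $\|\mu_\pm\|\le3$.

Next let the flow run freely for time $T$, and let $Y'$ be a particle from $0$. For large $T$, Lemma \ref{l:mix} gives
\[
\E\|\mu_\pm K_T\mp a_\pm K_T(\pm\Lambda e_1,\cdot)\|\le\delta .
\]
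For large $\Lambda$, Lemma \ref{l:pair} gives
\[
\E K_T\big(\pm\Lambda e_1,B(Y'_T\pm\Lambda e_1,\eta_0\Lambda)^c\big)\le\delta .
\]
By \eqref{e:s2} and Lemma \ref{l:pair}, the expected first moment about $Y'_T$ of the image of $\nu$ is bounded in terms of $\delta,T,\Lambda$. With probability at least $\frac12$, none of these five random quantities exceeds ten times its bound.

On this event recentre at $Y'_T$ and divide lengths by $\Lambda$. The resulting measure $\mu'$ is within $C\delta$ of $a_+\sigma_+-a_-\sigma_-$, where $\sigma_\pm$ are probability measures on $B(\pm e_1,\eta_0)$. Its positive and negative parts are then within $C\delta$ of $a_\pm\sigma_\pm$. They have equal mass and are dominated by the image of $\nu$. For small $\delta$, normalising them gives the required splitting.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:main}]
The measure $\mu:=\delta_{re_1}-\delta_0$ is $(0,I_0)$-split with amplitude $1$ at scale $r/2$. Let $k\asymp\log(1/r)$ be the integer with $2^{k}r/2\in(\frac12,1]$. For small $r$ we have $k\ge\lambda$. Given a large integer $n$, write
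\[
k=j+\lambda+l(n+\lambda),\qquad 0\le j<n+\lambda,\quad l\ge0 .
\]
Apply Lemma \ref{l:double} $j$ times and then Lemma \ref{l:regen}. Continue with $l$ blocks, each consisting of $n$ applications of Lemma \ref{l:double} and one of Lemma \ref{l:regen}.

In Lemma \ref{l:double} we always use the parameter $16(n+\lambda)$, so that $\eta$ stays below $\frac14$. The first moment stays below $I_0$ during the first $j$ steps. After the $n$ steps of a later block it is at most $(\frac34)^nI_1+\frac12I_0\le I_0$. Hence Lemma \ref{l:regen} applies each time.

By independence of the increments of $W$, with probability at least $\exp(-Ck\Psi_+(n))$ we arrive at a measure $\mu'$ which is sharply split at a scale in $(\frac12,1]$, with amplitude $a\ge4^{-1-k/n}$. Since $\mathcal A\chi$ is bounded, we have, conditionally on this outcome,
\[
\E\|\mu'K_t\|_\chi^2=\iint P_t\chi(|x-y|)\mu'(\mathrm dx)\mu'(\mathrm dy)\ge\|\mu'\|_\chi^2-Ca^2t .
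\]
By \eqref{e:sharp} this gives $\E V(\mu')\ge ca^2$, while $\E V(\mu')^2\le Ca^4$ by Lemma \ref{l:V}. The Paley--Zygmund inequality yields
\begin{equation}\label{e:low}
\PP\big(V(\mu)\ge c\,16^{-k/n}\big)\ge\exp(-Ck\Psi_+(n)).
\end{equation}
For $n=\lceil p\rceil$ we conclude that $S_p(r)\ge\E V(\mu)^{p/2}\ge c^p4^{-k}\exp(-Ck\Psi_+(p))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:front}]
For the lower bound take $n=k$ in \eqref{e:low} and use that the increment is conditionally Gaussian. For the upper bound apply Markov's inequality and Theorem \ref{t:main} with $p=(\log(1/r))^{1/2}$. Then $(Cp/h)^p=r^{-o(1)}$ and $\Psi_-(p)\asymp\Psi_-(\log(1/r))$.
\end{proof}

\subsection{Proofs for Section \ref{s:quenched}}

\subsubsection{Steering by selection}

\begin{definition}
A \textbf{steered step of speed $v$ and cost $H$} assigns to $x\in\R^d$ and a unit vector $e$ a random point $X'$, depending only on $W|_{[0,1]}$ and independent auxiliary randomness, such that
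\[
\PP^W(X'\in\cdot)\le2^HK_1(x,\cdot),\qquad\E X'=x+ve .
\]
\end{definition}

\begin{lemma}\label{l:step}
There is $v_0>0$ such that a steered step of speed $v_0$ and cost $1$ exists for all $m\le1$. If $\xi=1$ and $v$ is large, a steered step of speed $v$ and cost $\exp(Cv^{2/3}\log v)$ exists for all $m\le c/(1+v)$.
\end{lemma}

\begin{proof}
It suffices to achieve $e\cdot\E(X'-x)\ge v$. Indeed, conjugating the rule with a uniformly random orthogonal map fixing $e$ removes the other components of the mean. Using an ordinary particle with a suitable probability lowers the speed.

For the first claim, launch two particles from $x$ and keep the one with the larger $e$-coordinate at time $1$. The cost is $1$. If $Z$ denotes their difference, the speed is $\frac12\E|e\cdot Z_1|$, which is bounded below by isotropy and Lemma \ref{l:mix}.

Let $\xi=1$. Suppose that for $m\le c_*/(1+v)$ we have a step of speed $v\ge v_0$ and cost $H$ with
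\begin{equation}\label{e:A}
\|X'-Y_1\|_{L^4}\le A:=C_*(1+v),
\end{equation}
where $Y$ is a further particle from $x$. For large $C_*$ this holds for the step just constructed. We shall increase the speed by $cv^{1/3}$.

Fix a unit vector $e'\perp e$, an integer $M\ge A^2$ and $\varepsilon:=av^{-1/3}$ with a small constant $a$. Run two conditionally independent chains $X^\pm$ of $M$ steered steps from $x$, in the directions $e_\pm:=\sqrt{1-\varepsilon^2}\,e\pm\varepsilon e'$. Then
\[
Z_k:=X_k^+-X_k^-=2\varepsilon vk\,e'+U_k
\]
with a martingale $U$. Given the past, an increment of $U$ differs by at most $4A$ in $L^4$ from the increment of the separation of two particles started at $X_k^\pm$. For $u:=\|U_M\|_{L^4}$, Burkholder's inequality and Lemma \ref{l:pair} give $u^2\le CM(A^2+\varepsilon vM+u)$. Hence
\begin{equation}\label{e:U}
u\le CM(1+\varepsilon v)^{1/2},
\end{equation}
with $C$ independent of $a$ and $C_*$.

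By \eqref{e:Q} and Lemma \ref{l:pair}, the conditional variance of $e\cdot(U_{k+1}-U_k)$ is at least $c(|Z_k|\wedge m^{-1})-CA^2$. Moreover
\[
\E(|Z_k|\wedge m^{-1})\ge\E|Z_k|-m\E|Z_k|^2\ge2\varepsilon vk-CmM^2(1+\varepsilon v)^2 .
\]
Take $M=\lceil C(a)A^2\rceil$ and assume $mM\le c_*/(1+v)$, with $c_*=c_*(a)$ small. Summing over $k$ gives $\E(e\cdot U_M)^2\ge c\varepsilon vM^2$. By H\"older's inequality and \eqref{e:U},
\[
\E|e\cdot Z_M|\ge\frac{\|e\cdot U_M\|_{L^2}^3}{u^2}\ge cM\frac{(\varepsilon v)^{3/2}}{1+\varepsilon v}\ge ca^{3/2}v^{1/3}M .
\]

Keep the endpoint with the larger $e$-coordinate. Its mean progress per unit time is at least $v-a^2v^{1/3}+ca^{3/2}v^{1/3}$, which exceeds $v+c'v^{1/3}$ for small $a$. Its conditional law is at most $2^{HM+1}K_M(x,\cdot)$. The argument for \eqref{e:U} also applies to the martingales $X_k^\pm-Y_k-kve_\pm$. It gives $\|X_M^\pm-Y_M\|_{L^4}\le CM(1+v)$ with $C$ independent of $C_*$.

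Finally divide lengths and times by $M$. Since $\gamma=1$, this preserves speeds and replaces $m$ by $mM$. We obtain a step of speed $v+c'v^{1/3}$ and cost $HM+1$, for all cutoffs up to $c_*/(1+v)$. It satisfies \eqref{e:A} if $C_*$ was chosen large. A given large speed $v$ is reached after $Cv^{2/3}$ rounds, each of which multiplies the cost by at most $Cv^2$.
\end{proof}

\begin{lemma}\label{l:merge}
If $\xi<1$, let $(v,H)=(v_0,1)$. If $\xi=1$, let $v$ be large and $H=\exp(Cv^{2/3}\log v)$ as above. For $N\ge CH^C$, $T:=9N/v$, $m\le T^{-1/\gamma}$ and $|x-y|\le N$,
\[
\PP\big(O_T(x,y)<2^{-HT-1}\big)\le2\exp(-cvN^{1-\xi}).
\]
\end{lemma}

\begin{proof}
Assume $x\ne y$. We move a pair of points, starting from $(x,y)$. Denote their current distance by $\rho$ and put $\rho_0:=C_1H^2$.

If $\rho>\rho_0$, the second point moves as a particle for time $1$. The first makes a steered step in the direction of the second. By Lemma \ref{l:pair} and the bound on its conditional law, the steered point ends within $CH$ in the norm $\|\cdot\|_\psi$ of a particle with the same starting point. So the change $h$ of the separation $z$ satisfies $\|h\|_\psi\le C(H+\rho^{\xi/2})$. From $|z+h|\le\rho+z\cdot h/\rho+|h|^2/(2\rho)$ we get
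\[
\E\Delta\rho\le-v+C\big(H^2/\rho+\rho^{\xi-1}\big)\le-v/2
\]
for large $C_1$. Here we use that $\xi<1$ or that $v$ is large.

If $0<\rho\le\rho_0$, we use the maximal coupling of the two kernels over a time $t_0:=(C_2\rho_0)^\gamma$. By Lemma \ref{l:mix} the points merge with probability at least $\frac12$. Comparing both with a third particle gives $\|\Delta\rho\|_\psi\le C\rho_0$.

Let $S:=\rho$ before merging and $S:=-(C_3\rho_0+vt_0)$ upon merging. Let $t$ denote the elapsed time. For large $C_3$ and $N\ge CH^C$, every step from $0<\rho\le2N$ satisfies, given the past,
\[
\E\Delta S\le-\tfrac v2\Delta t,\qquad\|\Delta S\|_\psi\le CN^{\xi/2},\qquad 1\le\Delta t\le N/v .
\]
Put $\lambda:=cvN^{-\xi}$. Since $\lambda N^{\xi/2}$ is small, $\E\ee^{\lambda\Delta S}\le\exp(\lambda\E\Delta S+C\lambda^2N^\xi)$. Thus $\exp(\lambda(S+vt/4))$ is a supermartingale for small $c$.

Stop as soon as the points merge, or $\rho>2N$, or $t\ge8N/v$. This happens by time $T$ and after at most $T$ steps. Without merging we have $S+vt/4\ge2N$ at that moment. So merging fails with probability at most $\ee^{-\lambda N}$, and
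\[
\PP\big(\PP^W(\text{merging})<\tfrac12\big)\le2\ee^{-\lambda N}.
\]
After stopping, let the points move as particles until time $T$, together if they have merged. Given $W$, their laws at time $T$ are at most $2^{HT}K_T(x,\cdot)$ and equal to $K_T(y,\cdot)$, respectively. This follows from the flow property by conditioning on one step at a time. Hence $O_T(x,y)\ge2^{-HT}\PP^W(\text{merging})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:overlap}]
Rescale Lemma \ref{l:merge} so that $T$ becomes $1$. This covers all $m\le1$, and the distance $N$ becomes $R$ with $R^\gamma=N^\gamma/T=vN^{1-\xi}/9$. It remains to ensure $2^{-HT-1}\ge p^{-1/2}$. If $\xi<1$, take $N=c\log p$. If $\xi=1$, take $v=c\Psi_-(p)$ and $N=CH^C$. For small $c$, the quantity $v^{2/3}\log v$ is then at most a small multiple of $\log\log p$, so that $HT\le(\log p)^{1/2}$.
\end{proof}

\subsubsection{A speed limit}

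Let $N=2^n$ be large. We work under a law with drift of class $L$ in the sense of Appendix \ref{a:mart}. We assume $LN\le L_0$, where $L_0\le1$ is a small constant. Let $Y$ be a particle from $0$.

For a dyadic interval $J=[s_J,s_J+t_J]\subset[0,N]$ with $t_J\ge1$, put $\ell_J:=t_J^{1/\gamma}$ and $w_J:=\ell_J/t_J\le1$. From each $x\in\ell_J\Z^d$ we launch a particle at time $s_J$, called a \emph{marker}. A \emph{label} of $J$ is a pair $(x_J,c_J)\in\ell_J\Z^d\times w_J\Z^d$. It determines the marker $Y_J$ started at $x_J$, a \emph{guide} $\alpha_J$, and the noise along the guide:
\[
\alpha_J(s):=Y_J(s)+c_J(s-s_J),\qquad G_J:=\int_JW(\mathrm ds,\alpha_J(s)).
\]
Only countably many stochastic integrals are involved.

A continuous path $X$ induces labels. Take $x_J$ nearest to $X(s_J)$, and take $c_J$ so that $\alpha_J$ ends as near as possible to $X(s_J+t_J)$. Both errors are at most $C\ell_J$. We call $X$ \emph{regular} if
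\[
\sup_{[0,N]}|X-Y|\le6N^2\qquad\text{and}\qquad\sum_{J:\,t_J=1}|c_J|\le C_0N .
\]

\begin{lemma}\label{l:speed}
Let $C_0$ be a large constant. Put $v_N:=C$ if $\xi<1$ and $v_N:=Cn^{3/2}(\log n)^2$ if $\xi=1$.
\begin{enumerate}
\item A further particle started in $B(0,N^2)$ is regular with probability at least $1-C\ee^{-cN}$.
\item There is an event of probability at least $1-1/N$, determined by $W$, $Y$ and the markers, on which every regular path satisfies $|X(N)-Y_{[0,N]}(N)|\le v_NN$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:pair}, the first condition of regularity fails with probability at most $C\ee^{-cN}$. By the same lemma, $\ee^{c|c_J|}$ has bounded expectation given the past at time $s_J$ when $t_J=1$. The exponential Markov inequality gives part 1. We prove part 2 in four steps.

\emph{Step 1: Counting labels.}
Let $I$ have length $t\ge2$ and halves $I',I''$, and suppose that all three are labelled. Write $\ell,w$ for $\ell_I,w_I$. On each half four paths are defined, namely the marker and guide of $I$ and those of the half. For any two of them, $\alpha$ and $\alpha'$, let $D$ be their maximal distance on that half, and let $M$ be the martingale part of $\int(W(\mathrm ds,\alpha)-W(\mathrm ds,\alpha'))$ there. Put
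\[
\sigma_I:=1+\max\frac{(M^*)^2}{\ell(\ell+D)},\qquad\kappa_I:=w\sigma_I,\qquad a_I:=\frac{|c_I|+|c_{I'}|+|c_{I''}|}{w},
\]
with the maximum taken over both halves and all pairs. For each pair, and for any upper limit of integration within the half,
\begin{equation}\label{e:noise}
\frac1t\Big|\int\big(W(\mathrm ds,\alpha)-W(\mathrm ds,\alpha')\big)\Big|\le\sqrt{\kappa_I(\kappa_I+D/t)}+LD .
\end{equation}

A \emph{chain} is a run of consecutive intervals $I$ of one length, labelled together with their halves, subject to the following conditions. The first $x_I$ lies within $N^3$ of $Y(s_I)$. The point $x_{I'}$ lies within $C\ell$ of $x_I$. The point $x_{I''}$ lies within $C\ell$ of the end of $\alpha_{I'}$. The starting point of the next interval lies within $C\ell$ of the end of $\alpha_I$. The labels of a regular path make every run a chain.

We specify a chain by a \emph{code}. It lists the run and the lattice offset of the first point from $Y$, for which there are at most $N^C$ choices. For each $I$ it also lists three velocities and three bounded lattice offsets. For a fixed code all the paths are adapted. By Lemma \ref{l:pair}, each $D/\ell$ has expectation at most $C(2+a_I)$ given the past at time $s_I$. By Lemma \ref{l:self}, the same then holds for $\ee^{c\sigma_I}$. For large $C'$, summing over the velocities therefore gives
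\[
\E\sum_{\text{codes}}\exp\sum_I\big(c\sigma_I-C'\log(2+a_I)\big)\le N^C .
\]
Consequently, with probability at least $1-1/N$, every chain satisfies
\begin{equation}\label{e:chain}
\sum_I\sigma_I\le C\sum_I\log(2+a_I)+Cn .
\end{equation}
The rest of the proof is deterministic.

\emph{Step 2: One interval.}
Fix a regular path and let
\[
b_J:=\big(X(s_J+t_J)-X(s_J)-G_J\big)/t_J .
\]
For a given $I$ write $\kappa=\kappa_I$, and use primes for the quantities of the halves. Put
\[
r:=2+\kappa+|b'|+|b''|,\qquad\Delta:=|b'-b''|,\qquad f:=\sqrt{\kappa r}+Ltr ,
\]
so that $\kappa\le f\le2r$. For $J\in\{I,I',I''\}$, the vector $t_J(c_J-b_J)$ is $G_J$ minus the increment of $Y_J$, up to an error $O(\ell)$. By \eqref{e:noise},
\[
|c_J-b_J|\le C\big(\kappa+\sqrt{\kappa|c_J|}+Lt|c_J|\big).
\]
For small $L_0$ this implies
\begin{equation}\label{e:bc}
\kappa+|c_J|\asymp\kappa+|b_J|,\qquad|c'-b'|+|c''-b''|\le Cf .
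\end{equation}

The markers $Y_{I'}$ and $Y_I$ start within $C\ell$ of each other. By \eqref{e:noise} they stay within $C\kappa t$ on $I'$. Hence $Y_{I''}-Y_I$ starts at $c't/2+O(\kappa t)$. By \eqref{e:noise} it is $O(rt)$ on $I''$, and by a second application it equals $c't/2+O(ft)$ throughout $I''$. Evaluating at the end of $I$ gives $c_I=\frac12(c'+c'')+O(f)$.

It follows that both $\alpha_{I'}$ and $\alpha_{I''}$ stay within $C(\Delta+f)t$ of $\alpha_I$. We have
\[
b_I-\tfrac12(b'+b'')=(G_{I'}+G_{I''}-G_I)/t .
\]
Apply \eqref{e:noise} once more, and note that $\sqrt{\kappa f}\le C(\kappa^{2/3}r^{1/3}+Ltr)$ because $\kappa\le r$. The result is
\begin{equation}\label{e:one}
\big|b_I-\tfrac12(b'+b'')\big|\le C\big(\sqrt{\kappa\Delta}+\kappa^{2/3}r^{1/3}+Ltr\big).
\end{equation}

\emph{Step 3: Convexity.}
Define
\[
\varphi(b):=\sum_{k\ge1}k^{-2}\big(\sqrt{4^k+|b|^2}-2^k\big).
\]
This function is convex and $2$-Lipschitz, with $|b|-2\le\varphi(b)\le2|b|$. On $B(0,r)$ its Hessian is at least $c/(r\log^2r)$, as the term with $2^{k-1}<r\le2^k$ shows. Put $E_I:=\varphi(b_I)-\frac12(\varphi(b')+\varphi(b''))$. Then \eqref{e:one} gives
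\begin{align}
E_I&\le C\big(\sqrt{\kappa r}+Ltr\big),\label{e:E1}\\
E_I&\le C\big(\kappa^{2/3}(r\log^2r)^{1/3}+Ltr\big).\label{e:E2}
\end{align}
For the second bound we maximised $C\sqrt{\kappa\Delta}-c\Delta^2/(r\log^2r)$ over $\Delta$.

\emph{Step 4: Summing over the levels.}
Let $B_j$ be the average of $\varphi(b_J)$ over the intervals of length $2^j$. For $j\ge1$ define the averages $\bar\sigma_j,\bar\kappa_j,\bar r_j$ likewise, and let $w_j=2^{-j(1-\xi)/\gamma}$. We have $\bar r_j\le6+2B_{j-1}+\bar\kappa_j$, and $a_I\le Cr/w$ by Step 2. Apply \eqref{e:chain} to the whole level and use Jensen's inequality. Absorbing a term $C\log\bar\sigma_j$ into the left-hand side, we find
\begin{equation}\label{e:avg}
\bar\sigma_j\le C\log\frac{2+B_{j-1}}{w_j}+Cn2^{j-n}.
\end{equation}
By regularity and \eqref{e:bc}, $B_0\le C(C_0+\bar\kappa_1)$. Together with \eqref{e:avg} for $j=1$ this yields $B_0\le C$.

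Let $\xi<1$. Since $n2^{j-n}\le j$, \eqref{e:avg} gives $\bar\kappa_j\le Cjw_j(1+B_{j-1})$. Averaging \eqref{e:E1}, we get
\[
1+B_j\le\big(1+C\sqrt{jw_j}+CL2^j\big)(1+B_{j-1}).
\]
The product of these factors is bounded. Thus $B_n+\bar\kappa_n\le C$.

Let $\xi=1$, so that $w=1$. Applied to a single interval, \eqref{e:chain} gives $\kappa\le C(n+\log r)$. For $r\ge n^3$ we therefore have $\sqrt{\kappa r}\le Cr/n$ and use \eqref{e:E1}. For $r<n^3$ we use \eqref{e:E2}. H\"older's inequality then gives
\[
B_j\le B_{j-1}+C(\bar\kappa_j\log n)^{2/3}\,\bar r_j^{1/3}+C(n^{-1}+L2^j)\,\bar r_j .
\]
As long as $B_{j-1}\le n^3$, we have $\bar\kappa_j\le C(\log n+n2^{j-n})$ and $\bar r_j\le C(n+B_{j-1})$. So $y_j:=(n+B_j)^{2/3}$ satisfies
\[
y_j\le\big(1+C/n+CL2^j\big)y_{j-1}+C(\bar\kappa_j\log n)^{2/3}.
\]
This implies $y_j\le Cn(\log n)^{4/3}$. Hence $B_j\le Cn^{3/2}(\log n)^2\le n^3$, and the induction runs up to $j=n$.

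In both cases $|X(N)-Y_{[0,N]}(N)|\le CN(1+\bar\kappa_n+B_n)\le v_NN$ by \eqref{e:bc}.
\end{proof}

\subsubsection{Proof of Proposition \ref{p:steer}}

Subtracting the constant $g(0)$ is not compatible with compact support, so we first record how the reference point moves. Let $Y$ be a particle from $0$, and let $z_s$, $0\le s\le1$, be the trajectory of $g$ from $0$. For $\tau\le1$ put
\[
\widehat Y_t:=Y_t-z_{t/\tau},\qquad u(t,x):=\tau^{-1}g(x-\widehat Y_t).
\]
The squared Cameron--Martin norm of $g$ is a constant multiple of $\int|\widehat g(k)|^2(m^2+|k|^2)^{(d+\xi)/2}\dd k$. It is translation invariant and bounded uniformly in $m\le1$. By Girsanov's theorem there is a law $\widetilde\PP$ under which $W$ has drift $u$ on $[0,\tau]$. Its density has second moment at most $\ee^{C/\tau}$, so
\begin{equation}\label{e:gir}
\PP(A)\ge\ee^{-C/\tau}\,\widetilde\PP(A)^2\qquad\text{for every event }A .
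\end{equation}
The density is a function of $(W,Y)$. Given $(W,Y)$, all other particles therefore remain independent with kernels $K$ under $\widetilde\PP$.

Suppose first that the Lipschitz constant of $g$ is at most $L_0$. Under $\widetilde\PP$ the process $\widehat Y$ is a martingale. For a particle $X$ from $x$, the difference $Z=X-\widehat Y$ solves $\mathrm dZ=\tau^{-1}g(Z)\dd t+\mathrm dM$, where $M$ is the martingale part of $X-Y$. By Gronwall's lemma,
\begin{equation}\label{e:gron}
|X_\tau-\widehat Y_\tau-\Phi(x)|\le3M^* .
\end{equation}
Lemma \ref{l:pair} gives $\widetilde\E M^*\le C\sqrt\tau(1+|x|)$. Hence \eqref{e:s2} holds for the point $\widehat Y_\tau$ with $\widetilde\PP$-probability at least $1-C\sqrt\tau$.

Now let $N$ be a power of $2$ between $C_4\log p$ and $2C_4\log p$, with a large constant $C_4$. Put
\[
\varrho:=\frac{\delta}{3v_NN},\qquad\tau:=N\varrho^\gamma,\qquad\text{so that}\quad\tau^{-1}\asymp v_N^\gamma N^{1-\xi}\asymp\Psi_+(p).
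\]
In the length unit $\varrho$ the time $\tau$ becomes $N$, the drift satisfies $LN\le L_0$, and $B(0,R)$ becomes a subset of $B(0,N^2)$. So Lemma \ref{l:speed} applies. In the original units, the markers of the whole time interval start from the lattice $\tau^{1/\gamma}\Z^d$.

Let $X$ be a particle with initial law $\nu/\|\nu\|$. Each of the following three events has $\widetilde\PP$-probability tending to $1$ as $p\to\infty$, uniformly in $\nu$ and $m$.
\begin{enumerate}
\item Given $W$, $Y$ and the markers, the probability that $X$ starts in $B(0,R)$ and is not regular is at most $\ee^{-cN}\le1/p$. This is Lemma \ref{l:speed}.1 combined with Markov's inequality.
\item Every regular path ends within $\delta/3$ of the marker launched nearest to its starting point. This is Lemma \ref{l:speed}.2.
\item For every $x\in\tau^{1/\gamma}\Z^d\cap B(0,R+1)$, the marker from $x$ ends within $\delta/3$ of $\widehat Y_\tau+\Phi(x)$. Indeed, there are at most $C\tau^{-d}$ such points. Each fails with probability at most $C\ee^{-c/\tau}$, by \eqref{e:gron} and Lemma \ref{l:pair}.
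\end{enumerate}
For large $p$ the map $\Phi$ varies by less than $\delta/3$ on a lattice cell. The three events thus imply \eqref{e:s1} for the point $\widehat Y_\tau$, and \eqref{e:gir} proves the claim.

For general $g$ write $\Phi=\Phi_0^k$, where $\Phi_0$ is the time-one map of $g/k$ and $g/k$ has Lipschitz constant at most $L_0$. Apply the case just proved $k$ times in succession, each time to the recentred image of $\nu$. Use $kp$ in place of $p$, a larger radius and a smaller $\delta$. The leaks add up to at most $\|\nu\|/p$. Since $\Phi_0$ is Lipschitz, the errors in \eqref{e:s1} and \eqref{e:s2} grow only by a constant factor. The probabilities multiply, and $k\Psi_+(kp)\le C\Psi_+(p)$. \qed

\appendix
\section{Tools}

\subsection{Martingale estimates}\label{a:mart}

A law has \emph{drift of class $L$} if $W-\int_0^\cdot u(s,\cdot)\dd s$ is a Brownian field with covariance $\Gamma_m$, for some bounded adapted $u$ which is $L$-Lipschitz in space. This includes $\PP$, with $L=0$. The following two lemmas hold for any such law, also conditionally on the past at the initial time.

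\begin{lemma}\label{l:pair}
Let $Z$ be the difference of two particles on $[0,t]$, where $Lt\le1$ and $Z_0=z$. Let $M$ be its martingale part. Then $Z^*\le3(|z|+M^*)$ and, for $h>0$,
\[
\PP(M^*\ge h)\le C\exp\Big(-\frac{ch^2}{t(|z|+h)^\xi}\Big),\qquad\|M^*\|_\psi\le C\big(t^{1/\gamma}+(t|z|^\xi)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
The first claim is Gronwall's lemma. By \eqref{e:Q}, the quadratic variation accumulated before $|M|$ reaches $h$ is at most $Ct(|z|+h)^\xi$. The exponential martingale inequality, applied to each coordinate, gives the tail bound. For $h=s(t^{1/\gamma}+(t|z|^\xi)^{1/2})$ with $s\ge1$ this bound is at most $C\ee^{-cs}$, because $\xi\le1$.
\end{proof}

\begin{lemma}\label{l:self}
Let $\alpha,\alpha'$ be continuous adapted paths on an interval of length at most $\ell^\gamma$, with maximal distance $D$. The martingale part $M$ of $\int(W(\mathrm ds,\alpha)-W(\mathrm ds,\alpha'))$ satisfies
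\[
\E\exp\Big(\frac{c(M^*)^2}{\ell(\ell+D)}\Big)\le C\,\E(1+D/\ell).
\]
\end{lemma}

\begin{proof}
Put $\sigma:=(M^*)^2/(\ell(\ell+D))$ and $A_k:=\{2^k\le1+D/\ell<2^{k+1}\}$. On $A_k$ the quadratic variation is at most $C2^k\ell^2$. Hence $\PP(\{\sigma\ge h\}\cap A_k)\le C\ee^{-ch}$ for all $k\ge0$. Summing over $k$ gives $\E[\ee^{2c'\sigma}/(1+D/\ell)]\le C$ for small $c'$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Smoothing by the two-point motion}

Sharper $L^2$ estimates of the following kind are proved in \cite{DGP}. We give a short argument because we need uniformity in $m$.

\begin{lemma}\label{l:mix}
For $m\le1$, two particles from the same point have expected distance at least $c$ at time $1$. Moreover, for every $\delta>0$ there is $C_\delta$ such that
\[
\E\|K_t(x,\cdot)-K_t(y,\cdot)\|\le\delta\qquad\text{whenever }C_\delta|x-y|\le t^{1/\gamma}\le1/m .
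\]
\end{lemma}

\begin{proof}
By scaling we may take $t=1$. The semigroup $P_t$ is symmetric in $L^2(r^{d-1}\mathrm dr)$, with Dirichlet form $\mathcal E(f)=\int q\,(f')^2r^{d-1}\dd r$. By \eqref{e:Q}, $q(r)\ge c(r\wedge1)^\xi$. Integrating $f'$ and using the Cauchy--Schwarz inequality gives
\[
|f(r)|^2\le C(r\wedge1)^{2-d-\xi}\big(\mathcal E(f)+\|f\|_2^2\big).
\]
As $d+\xi-2<d$, we obtain $\|f\|_s^2\le C(\mathcal E(f)+\|f\|_2^2)$ for some $s>2$. For a symmetric Markov semigroup, such an inequality bounds $\|P_t\|_{2\to\infty}$ in terms of $t$, $s$ and $C$ only, by the theorem of Varopoulos \cite[Section 2.4]{Da}. Duality and the spectral theorem then yield
\begin{equation}\label{e:ultra}
\|P_1\|_{1\to\infty}+\|\mathcal AP_1\|_{1\to\infty}\le C .
\end{equation}
By the Feller property, the distance at time $1$ is thus below $r$ with probability at most $Cr^d$, even when it starts from $0$. This proves the first claim.

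Let $\phi$ be a smooth radial probability density supported in $B(0,1)$, and let $h:=P_1(\phi*\phi)$. By \eqref{e:ultra}, $r^{d-1}qh'$ equals a constant plus $O(r^d)$. The constant vanishes because $h$ is bounded. For $r=|x-y|\le1$ and $\mu:=K_1(x,\cdot)-K_1(y,\cdot)$ it follows that
\[
\E\|\mu*\phi\|_{L^2}^2=2\big(h(0)-h(r)\big)\le Cr^\gamma .
\]
Let $Y$ be a further particle from $x$ and let $R\ge2$. Use the Cauchy--Schwarz inequality on $B(Y_1,R)$ and Lemma \ref{l:pair} outside this ball. This gives
\[
\E\|\mu*\phi\|_{L^1}\le CR^{d/2}r^{\gamma/2}+C/R .
\]
By Fatou's lemma the same bound holds for $\E\|\mu\|$. Choose first $R$ large and then $r$ small.
\end{proof}

\end{document}
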